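\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\Nn}{\mathbb N}\newcommand{\Pb}{\mathbb P}
\newcommand{\im}{{\rm i}}\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf a}\newcommand{\bu}{\mathbf u}
\newcommand{\A}{\mathcal A}\newcommand{\K}{\mathcal K}\newcommand{\Sc}{\mathcal S}
\newcommand{\Lc}{\mathcal L}\newcommand{\Rc}{\mathcal R}\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}\newcommand{\Nc}{\mathcal N}\newcommand{\M}{\mathfrak M}
\newcommand{\ad}{\operatorname{ad}}\newcommand{\dist}{\operatorname{dist}}
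\numberwithin{equation}{section}

\begin{document}
\title{ALMOST PERIODICITY OF TYPICAL SMALL SOLUTIONS OF THE NONLINEAR KLEIN--GORDON EQUATION}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the nonlinear Klein--Gordon equation on an interval, with Dirichlet boundary conditions and with no external parameter other than the mass. We prove that, for almost every mass, a small smooth Gaussian initial datum lies on a nonresonant invariant torus of full dimension, with probability tending to one as its size tends to zero. The corresponding solution is almost periodic. Each of its linear actions, and hence each of its Sobolev norms, is almost constant for all times. The proof is an infinite sequence of Birkhoff normal forms, in which the small divisors are controlled by the actions of the solution itself.
\end{abstract}

\tableofcontents

\section{Introduction}

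Two theories describe the small solutions of a Hamiltonian PDE on a bounded domain. KAM theory \cite{K87,W90,P96} produces quasiperiodic solutions. They are controlled for all times, but they lie on finite dimensional tori and fill a negligible part of the phase space. Birkhoff normal form theory \cite{Bam03,BG} controls all smooth solutions of size $\eps$, but only for times $\eps^{-r}$. The question behind the paper \cite{BG} of Bambusi and Gr\'ebert is what happens outside the KAM tori. We answer it, for all times and most data, for their first example with a constant potential:
\begin{equation}\label{kg}
u_{tt}-u_{xx}+mu+f(u)=0,\qquad u(t,0)=u(t,\pi)=0 .
\end{equation}
We show that most small smooth solutions lie on invariant tori of full dimension.

\smallskip
In finite dimension the corresponding statement is classical. Near a nonresonant elliptic equilibrium the Hamiltonian can be written as $h(I)$ plus a small remainder. If the Hessian of $h$ is invertible (the twist condition), the frequencies can be moved by moving the actions. The KAM theorem then gives tori whose relative measure tends to one at the equilibrium.

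Three difficulties appear for \eqref{kg}. First, an action moves the frequencies only by an amount comparable to its own size, and this size tends to zero along the modes. This is a poor lower bound for the divisor of a monomial of low degree made of high modes. Such monomials are the dangerous ones: the frequencies are asymptotically linear, so waves travelling in the same direction are almost resonant at every order. Second, the twist condition is needed uniformly in the number of modes, whereas the corrections to the Hessian have no decay off the diagonal. Third, a family of tori indexed by a large set of actions need not fill a large set of initial data.

\smallskip
For the first difficulty we fix a large integer $N$ and treat separately the monomials with at most $N$ high modes. Their divisors are controlled by the actions of finitely many \emph{low} modes, through an expansion of the $a$-th frequency in powers of $1/a$. To separate $N$ high modes one needs this expansion up to order $3N/2$. The monomials with more than $N$ high modes have very small divisors, and they destroy the expansion, but only at order close to $2N$. The gap between these two numbers closes the induction.

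For the second difficulty we measure the coefficients of the Hamiltonians in a Banach algebra of kernels which are bounded on $\ell^2$ up to terms of finite rank. For the third we use that the normalizing maps preserve volume and hardly change the Gaussian density.

\smallskip
Almost periodic solutions of wave equations were constructed by Bourgain \cite{Bo96} and by Cong and Yuan \cite{CY}, using infinitely many external parameters. For NLS with external parameters see \cite{P02,Bo05}. In that setting Biasco, Corsi, Gentile and Procesi \cite{BCGP} proved that such solutions fill sets of asymptotically full measure. The first infinite dimensional tori without external parameters are due to Bernier, Gr\'ebert and Robert \cite{BGR}, for NLS and on sparse sets of modes. They single out typicality as the main goal of the theory. Bernier and Procesi \cite{BP} removed the sparsity, and \cite{WY,Hu} treat perturbations of the modified KdV and Benjamin--Ono equations. For a non integrable equation \eqref{kg}, we know of no earlier construction of even one infinite dimensional torus.

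Several ingredients come from earlier work. The twist given by the quartic normal form is that of \cite{KP,P96}, and the representation of the Hamiltonians around a torus follows \cite{Bo05}. Monomials with many very high modes are postponed as in \cite{Bam03,BG}. Asymptotic expansions of the frequencies were used to prove nonresonance in \cite{Bo96,BG}, with a potential as parameter, and sextic terms were used to modulate frequencies in \cite{BFG}. Condition (b) of definition \ref{term} is a relative of the T\"oplitz--Lipschitz property of \cite{EK}. The transport of Gaussian measures is in the spirit of \cite{Tz}. Apart from classical facts, the only result we quote is the linear estimate \eqref{lin}.

\section{Statement of the main result}

Let $m>0$. Let $f$ be odd and real analytic near $0$, with $f'(0)=0$ and $f'''(0)\ne0$. Denote by $u_j,\dot u_j$ the components of $u,u_t$ on $\sqrt{2/\pi}\sin jx$, and put
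$$
\omega_j=\sqrt{j^2+m},\qquad z_j=\frac{\dot u_j-\im\omega_ju_j}{\sqrt{2\omega_j}},\qquad I_j=|z_j|^2,\qquad j\ge1 .
$$
Then \eqref{kg} reads $\dot z_j=\{z_j,H\}$, where
$$
H=\sum_j\omega_jI_j+\int_0^\pi\!\!\int_0^{u(x)}f(\tau)\,d\tau\,dx,\qquad
\{F,G\}=-\im\sum_j\left(\partial_{z_j}F\,\partial_{\bar z_j}G-\partial_{\bar z_j}F\,\partial_{z_j}G\right).
$$
Let $h^\mu$ be the space of the $z$ with $\sum j^{2\mu}|z_j|^2<\infty$, and let $h^\infty=\bigcap_\mu h^\mu$.

Fix $s\ge4$ and put $w(j)=(1+\log j)^s$. We denote by $\Pb$ the law of the random datum
\begin{equation}\label{gauss}
z_j=\rho_jg_j,\qquad \rho_j=\eps\,e^{-w(j)},
\end{equation}
where the $g_j$ are independent standard complex Gaussian variables. This measure has full support in $h^\infty$.

\begin{theorem}\label{main}
For almost every $m>0$ and all $f,s$ as above, there are $C,\eps_*>0$ with the following property. For $\eps<\eps_*$ there is a compact set $\mathcal T\subset h^\infty$ with
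$$\Pb(\mathcal T)\ge1-C|\log\eps|^{-2}$$
which is a union of invariant tori of full dimension. More precisely, each of these tori is the image of a continuous injective map $U:\T^{\Nn}\to h^\infty$, and:
\begin{itemize}
\item[(i)] there are rationally independent numbers $\Omega_j$, with $|\Omega_j-\omega_j|\le\eps^{1/300}$, such that $t\mapsto U(\theta-\Omega t)$ solves \eqref{kg} for every $\theta$;
\item[(ii)] there are numbers $\xi_j>0$ such that $|U_j(\theta)-\sqrt{\xi_j}e^{\im\theta_j}|\le\eps^{1/300}\sqrt{\xi_j}$ for all $j$ and $\theta$.
\end{itemize}
\end{theorem}

\begin{corollary}
With probability at least $1-C|\log\eps|^{-2}$, the solution with datum \eqref{gauss} is almost periodic in every Sobolev space, is not quasiperiodic, and fulfills
$$
|I_j(t)-I_j(0)|\le5\eps^{1/300}I_j(0)\qquad\text{for all } j\ge1,\ t\in\R .
$$
\end{corollary}
\begin{proof}
The bound follows from (ii), and almost periodicity from the continuity of $U$. By (ii) each $-\Omega_j$ belongs to the spectrum of the solution, so its frequency module has infinite rank.
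\end{proof}

\begin{remark}
The theorem covers the $\phi^4$ equation $f(u)=\pm u^3$. The amplitudes decay faster than any power of $j$, though more slowly than in any Gevrey class. We prove nothing for polynomial decay or for periodic boundary conditions. The exponents are not optimized.
\end{remark}

\section{The Normal Form}

Constants $C,c$ depend only on $m,f,s$, and $\eps$ is always taken small enough.

\subsection{Parameters}

Put $N=10^{15}$, $D=1.8N$, $L_0=\log(1/\eps)$ and $\ell_j=L_0+w(j)$, so that $\rho_j=e^{-\ell_j}$. At step $n\ge0$ we use
\begin{gather*}
L_n=1.01^nL_0,\qquad J_n=\max\{j:\ell_j\le NL_n\},\\
K_n=L_n(\log L_n)^{2.2},\qquad \beta_n=\frac{10^{-6}}{2N}\Big(1+\frac1{n+1}\Big),\\
r_n=e^{-10^8L_n},\quad \delta_n=e^{-2.02L_n},\quad \gamma_n=e^{-300L_n},\quad A_n=e^{1.02L_n}\qquad(n\ge1),\\
r_0=\eps^{1/400},\qquad \delta_0=\gamma_0=A_0^{-1}=J_0^{-C_0}.
\end{gather*}
The constant $C_0\ge10$ is given by lemma \ref{linear}. We set $t_n=r_n^{2.01}$, and $d_n$ is the largest power of $2$ not exceeding $t_n/4$. The index $n$ is dropped when possible. The symbol $o(L)$ refers to the limit $\eps\to0$, uniformly in $n$. One has
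\begin{equation}\label{par}
J,K=e^{o(L)},\qquad \gamma\le J^{-10},\qquad \gamma^{-9}\le r^{-10^{-4}},\qquad 4J\sqrt t\,e^{\beta w(J)}\le r/2 .
\end{equation}
At step $n$ the mode $j$ is \emph{active} if $\ell_j<L$, \emph{inactive} otherwise, and \emph{far} if $j>J$.

Define $\rho_j^-=L_0^{-1}j^{-5/8}\rho_j$ and $\rho_j^+=L_0j^{1/16}\rho_j$. The sets
$$
\A(\varsigma)=\{z:\ \varsigma^{-1}\rho_j^-\le|z_j|\le\varsigma\rho_j^+\ \text{ for all }j\}
$$
are compact in $h^\infty$, and $\Pb(\A(1))\ge1-CL_0^{-2}$. The sequence $\rho_j^+$ decreases and, for any fixed $C$,
\begin{equation}\label{tail}
\rho_j^+\le e^{-0.999\ell_j},\qquad \sum_{j>J}j^Ce^{C\log^{s-1}j}\rho^+_j\le e^{-0.999NL}.
\end{equation}

Let $\Xi=\{\xi:0\le\xi_j\le(\rho_j^+)^2\}$. For $\xi\in\Xi$ put $\zeta_j=d_n\lfloor\xi_j/d_n\rfloor$. A \emph{cell} of step $n$ is the set of the $\xi\in\Xi$ with a given $\zeta$. The cells are convex and nested. At step $0$ there is a single cell, with $\zeta=0$. At step $n\ge1$ one has $\zeta_j=0$ for $j>J_{n-1}$.

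Given a cell we write $y_j=I_j-\zeta_j$ for $j\le J$. The \emph{standard radii} are
$$
R_j=2\sqrt{t_0}\quad(n=0),\qquad
R_j=\max\big\{e^{-(\ell_j+\min(\ell_j,L_{n-1}))/200},\,2\sqrt{t_n}\big\}\quad(n\ge1),
$$
together with $y$-radii all equal to $t$. More generally, radii $(R_j,\tau_j)_{j\le J}$ are \emph{admissible} if $r^{2.02}\le\tau_j\le t$, $\zeta_j+\tau_j\le R_j^2$, and $\xi_j-\zeta_j\le\tau_j$ on the cell. The standard radii are admissible, and we use them unless otherwise stated.

\subsection{A class of Hamiltonians}

Let $\Sc$ be the space of the sequences of Fourier coefficients of bounded functions on the circle, with the $L^\infty$ norm. It is a Banach algebra for the pointwise product, and $\|g\|_{\ell^2}\le\|g\|_\Sc\le\|g\|_{\ell^1}$. Restriction to an arithmetic progression does not increase the norm. The sequences $1_{|a|>X}/a$ are bounded in $\Sc$ uniformly in $X$, because the partial sums of $\sum a^{-1}\sin a\theta$ are uniformly bounded.

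Let $\K$ be the space of the functions on $\Z^2$ of the form
$$
k(a,b)=k_0+\sum_{\mathfrak l}g_{\mathfrak l}(\mathfrak l(a,b))+E(a,b),
$$
where $\mathfrak l$ runs over the primitive integer linear forms up to sign. The norm is the infimum of $|k_0|+\sum\|g_{\mathfrak l}\|_\Sc+\|E\|_{\ell^2}$. For $\mathfrak l\ne\mathfrak l'$ one has $\|g(\mathfrak l)g'(\mathfrak l')\|_{\ell^2}\le\|g\|_{\ell^2}\|g'\|_{\ell^2}$, so $\K$ is a Banach algebra. Put
$$|X|_W=\|X\|_{\ell^2}+\Big|\sum_aX_a\Big|.$$
The Cauchy--Schwarz inequality and Parseval's identity give, for finitely supported $X,Y$,
\begin{equation}\label{bil}
\Big|\sum_{a,b}k(a,b)X_aY_b\Big|\le\|k\|_\K\,|X|_W|Y|_W .
\end{equation}

For $a\ge1$ put $v_a=z_a/\sqrt{\omega_a}$ and $v_{-a}=\bar v_a$. For $a\ne0$ put $\omega(a)=a\sqrt{1+m/a^2}$, and let $\omega(0)=0$. Then
\begin{equation}\label{field}
u=\frac1{2\sqrt\pi}\sum_{a\ne0}v_a(e^{\im ax}-e^{-\im ax}),\qquad \{v_a,v_{-a}\}=-\frac{\im}{\omega(a)} .
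\end{equation}
For $\kappa\in\Z^J$ we write $z^\kappa=\prod z_j^{\kappa_j^+}\bar z_j^{\kappa_j^-}$, and $|\kappa|=\sum|\kappa_j|$.

\begin{definition}\label{term}
A \emph{term} is an expression
$$
T=z^\kappa y^k\sum_{|a_i|>J,\ \sigma\cdot\ba=\nu}c(\ba)\,v_{a_1}\cdots v_{a_q},
$$
with $q\ge0$, $\sigma\in\{\pm1\}^q$, $\nu\in\Z$ and $c:\Z^q\to\C$. It carries a \emph{label} $\Lambda$ such that
$$\sum_j(|\kappa_j|+2k_j)w(j)\le\Lambda,\qquad |\nu|\le\Lambda J .$$
We denote by $|c|$ the smallest $B$ with the following two properties.
\begin{itemize}
\item[(a)] $\|c\circ\phi\|_\K\le B$ for every affine map $\phi:\Z^2\to\Z^q$.
\item[(b)] Let $x\mapsto\ba+x\bu$ be a line contained in the hyperplane $\sigma\cdot\ba=\nu$, where $\bu$ has exactly two nonzero entries, each equal to $\pm1$. Put $S=1+\|\ba\|_{\ell^1}+\Lambda J$. Then $c(\ba+x\bu)$ agrees, for integers $|x|>AS^3$, with a function which is holomorphic and bounded by $B$ on $\{x\in\C:|x|>AS^3\}$.
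\end{itemize}
The norm of the term is
$$\|T\|_\beta=|c|\,r^qe^{\beta(\Lambda+q)}\prod_jR_j^{|\kappa_j|}\tau_j^{k_j}.$$
A \emph{Hamiltonian} is a series of terms, and its norm is the sum of their norms. We write $\langle F\rangle$ for the average of $F$ over all the angles.
\end{definition}

All the operations below act separately on each labelled monomial and preserve reality. Terms which vanish as functions are discarded.

\begin{lemma}\label{bracket}
For admissible radii and $0<h\le\beta$,
$$
\|\{F,G\}\|_{\beta-h}\le Cr^{-2.02}h^{-1}K_G\|F\|_\beta\|G\|_\beta .
$$
Here $K_G=h^{-1}$ in general, and one can take $K_G=K+3$ if all the terms of $G$ have $\Lambda+q\le K+3$.
\end{lemma}
\begin{proof}
The bracket of two terms $T,T'$ is a sum of at most $2(\Lambda+q)(\Lambda'+q')$ contractions, which receive the label $\Lambda+\Lambda'$. Each contraction loses at most $r^{-2.02}$ in the radii. Rewriting $z_j\bar z_j$ as $\zeta_j+y_j$ costs nothing. It remains to bound the new coefficient by $C|c||c'|$.

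If the contracted mode is not far, the coefficient is $c(\ba)c'(\ba')1_{\sigma\cdot\ba=\nu}$, and the new hyperplane is $\sigma\cdot\ba+\sigma'\cdot\ba'=\nu+\nu'$. If it is far, the coefficient is
$$-\im\,c(\ba,b)\,c'(\ba',-b)\,1_{|b|>J}/\omega(b).$$
Here $b$ is the affine function of $\ba$ given by the constraint of $T$, and the constraint of $T'$ gives the new hyperplane. In both cases (a) holds because $\K$ is an algebra.

Take now a line as in (b). If the two moving indices belong to the same term, the other factors are constant along it. Otherwise, in the first case the indicator vanishes for $|x|>S$. In the second case $b$ moves with speed $\pm1$, and we obtain a line as in (b) for each of $T$ and $T'$. At the base point $|b|$ is bounded both by $\|\ba\|_{\ell^1}+\Lambda J$ and by $\|\ba'\|_{\ell^1}+\Lambda'J$. Hence the number $S$ of each induced line is at most that of the given line.
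\end{proof}

We consider linear parts $\Lc=\sum\Omega_jI_j$ which fulfill the following assumption, with $C$ independent of $n$.
\begin{itemize}
\item[(H)] One has $|\Omega_j-\omega_j|\le\eps^{1/300}$. For $a>J$, $\Omega_a=a+\lambda(a)$, where $\lambda$ is odd, $\|\lambda\|_\Sc\le C$ and $|\lambda(a)|\le C/|a|$. Moreover $\lambda$ extends holomorphically to $|a|>A/4$ with the same bound.
\end{itemize}
For $a\in\Z$ put $\Omega(a)=a+\lambda(a)1_{|a|>J}$. The \emph{divisor} of a monomial $M$ is
$$\Delta=\sum_{j\le J}\kappa_j\Omega_j+\sum_{i\le q}\Omega(a_i),$$
so that $\{\Lc,M\}=\im\Delta M$. A vector $\kappa\in\Z^J$ is \emph{relevant} if $\sum|\kappa_j|w(j)\le K$ and $\sum_{j\ \rm inactive}|\kappa_j|\le N$. A term is relevant if $\kappa$ is relevant, $\Lambda\le K$ and $q\le3$. The nonresonance condition is the following.
\begin{itemize}
\item[(NR)] For all relevant $\kappa\ne0$, all $q\le3$ and all $|a_i|>J$,
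$$\dist(\Delta,\Z)\ge\max\Big\{\gamma,\ \delta\prod_i|a_i|^{-4}\Big\}.$$
\end{itemize}

Fix a smooth even function $\psi_0$ with values in $[0,1]$, equal to $0$ on $[-\frac14,\frac14]$ and to $1$ outside $[-\frac12,\frac12]$. Put $\psi(x)=\psi_0(x/\gamma)$. For a relevant term, define $\Pi T$ and $\X T$ by multiplying $c$ by $\psi(\Delta)$ and by $\im\psi(\Delta)/\Delta$ respectively. On the other terms set $\Pi=\X=0$. Then $\{\Lc,\X T\}=-\Pi T$.

\begin{lemma}\label{mult}
Assume (H) and (NR). On Hamiltonians all of whose terms have $|\kappa|+q$ even, the operators $\Pi$ and $\X$ have norm at most $\gamma^{-9}$. If $T$ is relevant then $(1-\Pi)T=\langle T\rangle$.
\end{lemma}
The proof is given in the appendix.

\subsection{The main lemma and the iteration}

Put $i_*=400N$ and $\beta'=(\beta_n+\beta_{n+1})/2$. Given $P$, set $Z_0=0$ and $\Rc_0=P$. For $i<i_*$ define $\chi_i=\X\Rc_i$, write $\ad_iF=\{F,\chi_i\}$, and put
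$$
Z_{i+1}=Z_i+(1-\Pi)\Rc_i,\qquad
\Rc_{i+1}=\sum_{l\ge1}\Big(\frac{\ad_i^l(Z_i+\Rc_i)}{l!}-\frac{\ad_i^l\Pi\Rc_i}{(l+1)!}\Big).
$$
Then $e^{\ad_i}(\Lc+Z_i+\Rc_i)=\Lc+Z_{i+1}+\Rc_{i+1}$. We denote the output by
\begin{equation}\label{output}
H^+=\Lc+Z_{i_*}+\Rc_{i_*}=\Lc+(1-\Pi)P+G .
\end{equation}

\begin{lemma}\label{loop}
Assume (H) and (NR), and let the radii be admissible. Let all the terms of $P$ have $|\kappa|+q$ even, and let $\|P\|_{\beta_n}\le2r^{3.9}$. Then
$$
\|\Rc_i\|_{\beta'}\le2r^{3.9+i},\qquad \|Z_{i_*}\|_{\beta'}\le r^{3.8998},\qquad \|G\|_{\beta'}\le r^{4.8}.
$$
Moreover $\|e^{\ad_{i_*-1}}\cdots e^{\ad_0}F-F\|_{\beta'}\le r\|F\|_{\beta_n}$ for any Hamiltonian $F$.
\end{lemma}
\begin{proof}
At each of the $i_*$ iterations we decrease $\beta$ by $h=(\beta_n-\beta')/i_*$. Note that $h\ge c(\log L)^{-2}$. Apply lemma \ref{bracket} $l$ times with $h/l$ in place of $h$, and use $l^l\le e^ll!$. This gives
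$$
\|\ad_i^lF\|_{\beta-h}/l!\le\big(CKh^{-1}r^{-2.02}\|\chi_i\|_\beta\big)^l\|F\|_\beta\le\big(r^{-2.03}\|\Rc_i\|_\beta\big)^l\|F\|_\beta,
$$
where we used lemma \ref{mult} and \eqref{par}. By induction, $Z_i$, $\Rc_i$ and $\Pi\Rc_i$ have norm at most $r^{3.8998}$, and the norm of $\Rc_{i+1}$ is at most $r$ times that of $\Rc_i$. The estimates follow.
\end{proof}

We need to keep track of what is left of momentum conservation. Let $J^*$ be the largest $j$ with $(\rho_j^+)^2\ge d$, or $0$ if there is none. For $j>J^*$ one has $\zeta_j=0$, so $y_j=z_j\bar z_j$. The \emph{light factors} of a monomial are its factors $z_j,\bar z_j$ with $j>J^*$, including those contained in $y^k$ and in the $v$'s.
\begin{itemize}
\item[(M)] In each monomial the indices of the light factors can be given signs so that $|\sum\pm j|\le(\Lambda-e)J^*$. Here $e$ is the number of light factors which are not far.
\end{itemize}
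Brackets preserve (M). Indeed, if a light mode is contracted, one reverses all the signs in one of the two monomials when needed. Brackets also preserve the parity of $|\kappa|+q$.

The next proposition attaches to a cell a Hamiltonian $\Lc_n+P_n$. A cell is \emph{good} if this Hamiltonian is defined and $\Lc_n$ fulfills (NR). We then write $H_n^+$ and $G_n$ for the objects in \eqref{output}. At step $n\ge1$, a factor $z_j$ or $\bar z_j$ is called \emph{deep} if $j>J_{n-1}$.

\begin{proposition}[Iterative Lemma]\label{iter}
One has $H=\Lc_0+P_0$ with $\Lc_0=\sum\omega_jI_j$. For each cell of step $n\ge1$ contained in a good cell of step $n-1$, one has $H^+_{n-1}=\Lc_n+P_n$ up to a constant. In both cases (H) and (M) hold, $|\kappa|+q$ is even in every term, and $\|P_n\|_{\beta_n}\le r_n^{3.9}$.

For $n\ge1$ the frequencies of $\Lc_n$ and $\Lc_{n-1}$ differ by at most $r_{n-1}^{1.7}$, and the terms of $P_n$ split as $P^{\rm I}+P^{\rm II}+P^{\rm III}$, where:
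\begin{itemize}
\item[1)] the monomials of $P^{\rm I}$ depend only on the actions;
\item[2)] the monomials of $P^{\rm II}$ have at least four deep factors;
\item[3)] $P^{\rm III}$ is the sum of a Hamiltonian of norm at most $e^{-NL_{n-1}}$ and of terms with $\sum_{\ell_j\ge L_{n-1}}|\kappa_j|>N$.
\end{itemize}
\end{proposition}
\begin{proof}
By \eqref{field}, the part of $H$ of degree $l\ge4$ is a sum of $2^l$ expressions $c\sum_{\sigma\cdot\ba=0}v_{a_1}\cdots v_{a_l}$, with constants $|c|\le C^l$ and $l$ even. Each index is either left far or fixed at a value $|a|\le J_0$, and we take for $\Lambda$ the sum of $w(|a|)$ over the fixed indices. By \eqref{par} the norm of this part is at most $(Cr_0)^l$. This settles $n=0$.

Let $n\ge1$. We re-expand $Z_{i_*}+\Rc_{i_*}$ in the variables of step $n$. We substitute $y_j=\zeta_j^{(n)}-\zeta_j^{(n-1)}+y_j'$ for $j\le J_{n-1}$. Each formerly far index either stays far or is fixed at a value with $J_{n-1}<|a|\le J_n$. In the latter case we add $w(|a|)$ to $\Lambda$. This does not increase $|c|$, since $A$ and the numbers $S$ in (b) can only increase. Property (M) persists, since a factor which ceases to be light adds at most $J_n^*$ to the sum and lowers $e$ by one.

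Put $\vartheta=4r_n/r_{n-1}$. The radii $R_j$ do not increase with $n$, and $R_j=2\sqrt{t_n}$ for the new modes. Moreover $|\zeta_j^{(n)}-\zeta_j^{(n-1)}|\le t_{n-1}/4$ and $\vartheta^{-2}t_n\le t_{n-1}/16$. Together with \eqref{par}, this shows that the re-expansion does not increase norms, even if each deep factor gets an extra weight $\vartheta^{-1}$ and each $y'_j$ with $j\le J_{n-1}$ an extra weight $\vartheta^{-2}$. Call \emph{order} of a new monomial the number of its deep factors plus twice the number of these $y_j'$. The terms of order at least four thus gain a factor $\vartheta^4$, and
$$\vartheta^4r_{n-1}^{3.8998}\le r_n^{3.9}/4 .$$

We now sort the old terms. The remainder $\Rc_{i_*}$ and the terms with $\Lambda>K_{n-1}$ have total norm at most $e^{-NL_{n-1}}$, once $\beta'$ is lowered to $\beta_n$. They go to $P^{\rm III}$. Among the others, those with $q\ge4$ go to $P^{\rm II}$ and have order at least four.

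For a mode which is inactive at step $n-1$, the radius $R_j$ decreases by a factor $e^{-L_{n-1}/20200}$ at least. Hence the remaining terms with more than $N$ inactive factors in $z^\kappa$ gain a factor $r_n^4$. They go to $P^{\rm III}$.

What is left is relevant, and by lemma \ref{mult} it depends only on the actions. We drop its part of order $0$, add its part of order $2$ to $\Lc_{n-1}$, and call the rest $P^{\rm I}$. The frequencies change by at most $Cr_{n-1}^{3.8998}/t_{n-1}\le r_{n-1}^{1.7}$. For far $a$ the change is $\tilde c(a)/\omega(a)$, where $\tilde c$ is a sum of expressions $c(a,-a)1_{(\sigma_1-\sigma_2)a=\nu}$ and of their reflections under $a\mapsto-a$. So $\tilde c$ is even. By (a) it belongs to $\C+\Sc$, as one sees by letting the second variable tend to infinity. By (b) it is holomorphic for $|a|>A_{n-1}(1+K_{n-1}J_{n-1})^3$, and this radius is smaller than $A_n/4$. Both its norms are at most $r_{n-1}^{1.7}$, so (H) holds.
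\end{proof}

\subsection{The frequencies as functions of the actions}

We write $\partial_a=\partial/\partial I_a$ and $\omega X=(\omega_aX_a)_a$.

\begin{lemma}\label{eval}
Let $F$ be a Hamiltonian of step $n$, with admissible radii. Let $\xi$ belong to the cell, and put $\|F\|=\|F\|_{\beta'}$. Then
\begin{equation}\label{ev1}
\big|D^2\langle F\rangle(\xi)[\omega X,\omega Y]\big|\le r^{-4.1}\|F\|\,|X|_W|Y|_W .
\end{equation}
Let $i\le2$, $j\le J$ and $\phi(a)=\partial_j^i\partial_a\langle F\rangle(\xi)$. Then $|\phi(a)|\le r^{-2.1(i+1)}\|F\|$, and there are numbers $e_l$, with $l\le D$ odd, such that for all $a\ge1$
\begin{equation}\label{ev2}
\max_l|e_l|+a^{D+1}\Big|\phi(a)-\sum_le_la^{-l}\Big|\le r^{-7}(AJ^3)^{D+1}\|F\| .
\end{equation}
Finally, let $\ell\le NL$. Suppose that in each monomial an action $I_k$ with $\ell_k\ge\ell$ and $\zeta_k=0$ survives the differentiations. Then these bounds can be multiplied by $r^{-2.1}e^{-1.99\ell}$.
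\end{lemma}
\begin{proof}
Only terms with $\kappa=0$ contribute. A derivative in $y_j$ costs $\Lambda/\tau_j$, and powers of $\Lambda$ and $q$ are absorbed by $e^{\beta'(\Lambda+q)}$.

Call $\ba$ balanced if each $a>0$ occurs in it as often as $-a$, say $n_a(\ba)$ times. Put $\tilde c=c\,1_{\sigma\cdot\ba=\nu}$, which still fulfills (a). The average of the far part is the sum of $\tilde c(\ba)\prod|v_{a_l}|$ over balanced $\ba$, where $|v_a|^2=\xi_a/\omega_a$. For $a>J$ its derivative $\partial_a$ is
\begin{equation}\label{der}
\frac1{\omega_a}\sum_{\rm positions}\ \sum_{\ba'\ \rm balanced}\frac{\tilde c(a,-a,\ba')}{1+n_a(\ba')}\prod_l|v_{a'_l}| .
\end{equation}
The first sum runs over the $q(q-1)$ ways of inserting $a$ and $-a$. The derivative $\partial_a\partial_b$ is given by the same formula, with $\tilde c(a,-a,b,-b,\ba')$ and denominator $\omega_a\omega_b(1+n_a)(1+n_b+\delta_{ab})$.

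Fix the positions and $\ba'$. The numerator has norm at most $|c|$ in $\K$. Dividing $X_a$ by $1+n_a$ multiplies $|X|_W$ by at most $q+1$, and $\delta_{ab}$ affects only the diagonal. So \eqref{bil} applies. The sum over $\ba'$ is controlled by \eqref{tail}. For the modes $j\le J$ we use $\sum_{j\le J}\omega_j|X_j|\le CJ^{3/2}|X|_W$. This proves \eqref{ev1} and the bound on $|\phi|$.

For fixed $\ba'$, the sum over the positions in \eqref{der} agrees for $a>AS^3$ with an even bounded holomorphic function, by (b). Lines which are not contained in the hyperplane contribute nothing for such $a$. The function $1/\omega(a)$ is odd. Now let a sequence be bounded by $B$, and suppose that it agrees for $a>\varrho$ with a function holomorphic and bounded by $B$ on $|a|>\varrho$. By the Cauchy estimates its coefficients at infinity are at most $B\varrho^l$, and the remainder is at most $CB(\varrho/a)^{D+1}$ for all $a\ge1$. We apply this with $\varrho=AS^3$, and absorb the powers of $\|\ba'\|_{\ell^1}$ by \eqref{tail}. The derivatives $\partial_a$ with $a\le J\le A$ go to the remainder. This gives \eqref{ev2}.

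For the last statement, bound the surviving action by \eqref{tail} instead of by its radius.
\end{proof}

On a good cell of step $n$ put $h_n=\langle H_n^+\rangle$. Up to a constant, $h_n-h_{n-1}=\langle G_n\rangle$. At step $0$ one has $\zeta=0$, so $h_0=\sum\omega_jI_j+h^{(4)}+h^{(6)}+\dots$, where $h^{(l)}$ is homogeneous of degree $l$ in $z$. Averaging $\int u^4$ gives, as in \cite{P96},
\begin{equation}\label{twist}
D^2h^{(4)}[\omega X,\omega Y]=\frac{f'''(0)}{16\pi}B(X,Y),\qquad B(X,Y)=4\sum_aX_a\sum_aY_a-\sum_aX_aY_a .
\end{equation}
For $a>3j$, the quantities $\partial_j\partial_ah^{(4)}$ and $\partial_j^2\partial_ah^{(6)}$ are explicit functions of $a$, independent of $\eps$ (see the append ix). We denote by $\bar e^{1j}_l$ and $\bar e^{2j}_l$ their coefficients of $a^{-l}$ at infinity. The constant $j_0$ below is fixed by lemma \ref{sextic}.

\begin{proposition}\label{freq}
On a good cell of step $n$ the following holds.
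\begin{itemize}
\item[1)] If $n\ge1$, then $|\partial_a(h_n-h_{n-1})|\le e^{-1.9NL_{n-1}}$ for all $a$.
\item[2)] $|D^2(h_n-h^{(4)})[\omega X,\omega Y]|\le C\eps|X|_W|Y|_W$.
\item[3)] For $i=1,2$ and $j\le j_0$ there are functions $e^{ij}_l(\xi)=\bar e^{ij}_l+O(\eps)$ such that
$$\Big|\partial_j^i\partial_ah_n(\xi)-\sum_{l\le D\ \rm odd}e_l^{ij}(\xi)a^{-l}\Big|\le Ca^{-D-1}\qquad\text{for all }a\ge1 .$$
\end{itemize}
\end{proposition}
\begin{proof}
At step $0$, an action survives the differentiations in every term other than the explicit ones. Apply the last statement of lemma \ref{eval} with $\ell=L_0$. Since $r_0=\eps^{1/400}$ and $A_0J_0=\eps^{-o(1)}$, these terms contribute $O(\eps)$ in 2) and 3).

Let $n\ge1$. By \eqref{ev1}, $G_n$ contributes at most $r_n^{0.7}$ to 2). For 1) and 3) we use a second system of radii. Put $\eta=e^{-0.98L_{n-1}}$. Multiply $R_j$ by $\eta$ whenever $\ell_j\ge L_{n-1}$, and take $\tau_j=\min(t,R_j^2/4)$ with the new $R_j$. These radii are admissible, because $\eta R_j\ge e^{-0.99\ell_j}$ for the modes concerned. They are smaller than the standard ones, and with them $\|P^{\rm III}\|\le2\eta^Nr^{3.9}$.

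Apply lemma \ref{loop} to $P^{\rm I}+P^{\rm II}+\tau P^{\rm III}$, with $\tau\in\C$ and $|\tau|\le\eta^{-N}/2$. The resulting $G$ is holomorphic in $\tau$. By the Cauchy estimates, the part of $G_n$ which is at least quadratic in $P^{\rm III}$ has norm at most $\eta^{2N}=e^{-1.96NL_{n-1}}$.

The rest of $G_n$ consists of nested brackets of monomials of $P_n$, at most one of which comes from $P^{\rm III}$. Each nested bracket contains a factor in the range of $\X$.

Suppose first that no monomial comes from $P^{\rm II}$. The operator $\X$ kills the functions of the actions, and a bracket with such a function preserves each Fourier mode in the angles. So the result has zero average.

Suppose next that some monomial comes from $P^{\rm II}$. Let $b_1,b_2,\dots$ be the nonzero numbers of deep factors of the monomials involved. A bracket removes at most two deep factors, and does so only if both its arguments have some. By induction the result has at least $2+\sum(b_l-2)$ deep factors. In this sum a monomial of $P^{\rm II}$ contributes at least $2$, one of $P^{\rm I}$ at least $0$, and one of $P^{\rm III}$ at least $-1$. So there are at least three deep factors, hence at least two deep actions in the average. One of them survives $\partial_j^i\partial_a$, and lemma \ref{eval} applies with $\ell=NL_{n-1}$.

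Altogether $|\partial_j^i\partial_a\langle G_n\rangle|\le e^{-1.95NL_{n-1}}$ for $i\le2$, which gives 1). The left side of \eqref{ev2} for $G_n$ is at most $e^{-1.95NL_{n-1}}(A_nJ_n^3)^{D+1}$. Since $1.02\times1.01\times1.8<1.86$, this is at most $e^{-L_n}$. Summing over the steps gives 3).
\end{proof}

\section{Verification of the Nonresonance Properties}

\subsection{The linear frequencies}

We use the following result (\cite{Bam03}; \cite[Section 5.1]{BG}). For almost every $m>0$ and every $l$ there are $c,\alpha>0$ such that
\begin{equation}\label{lin}
\dist\Big(\sum_{j\le M}k_j\omega_j,\ \Z\Big)\ge cM^{-\alpha}\qquad\text{for all } M\geq1,\ k\in\Z^M,\ 0<|k|\le l .
\end{equation}
From now on $m$ is such a mass.

\begin{lemma}\label{linear}
There is $C_0$ such that, for $J$ large, $\kappa\in\Z^J$ with $0<|\kappa|\le N$, $q\le3$ and $|a_i|>J$,
$$\dist\Big(\sum\kappa_j\omega_j+\sum\omega(a_i),\ \Z\Big)\ge J^{-C_0}.$$
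In particular the cell of step $0$ is good.
\end{lemma}
\begin{proof}
We argue by induction on $q$, starting from \eqref{lin}. Suppose that the bound $J^{-C}$ holds for $q-1$. If some $|a_i|$ exceeds $mJ^C$, then $\omega(a_i)$ is within $J^{-C}/2$ of an integer and can be dropped. Otherwise \eqref{lin} applies with $M\le J^{C+1}$.
\end{proof}

\subsection{The modulated frequencies}

Under $\Pb$ the actions $\xi_j=|z_j|^2$ are independent exponential variables with means $\rho_j^2$.

\begin{proposition}\label{measure}
For $n\ge1$, the probability that $\xi$ lies in a good cell of step $n-1$, but not in a good cell of step $n$, is at most $e^{-L_n/100}$.
\end{proposition}
\begin{proof}
\emph{Step 1: reduction.} It is enough to ensure that
\begin{equation}\label{nr2}
\dist(\Delta,\Z)\ge2\delta\prod|a_i|^{-4}
\end{equation}
for all relevant $\kappa\ne0$, $q\le3$ and $J<|a_i|\le e^{60L}$. To see this, order the $|a_i|$ increasingly. Let $i$ be the first index with $|a_i|>C\delta^{-1}\prod_{l<i}|a_l|^4$, where $C$ is large, and drop $a_i$ and the following indices. By (H) this changes $\dist(\Delta,\Z)$ by at most $\delta\prod_{l<i}|a_l|^{-4}$. The indices which are kept are at most $e^{2.1L}$, $e^{10.5L}$ and $e^{52.5L}$ respectively. So \eqref{nr2} implies (NR).

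The number of relevant $\kappa$ is $e^{o(L)}$. Indeed, with $h=(\log K)^{-2.5}$ it is at most
$$e^{hK}\prod_j\big(1+Ch^{-1}e^{-hw(j)}\big).$$
Here $hK=o(L)$, and $e^{-hw(j)}\le j^{-2}$ as soon as $\log j\ge2(\log K)^{5/6}$.

\emph{Step 2: passage to a coarse cell.} Let $n'<n$ be the last step with $d_{n'}\ge e^{-L/10}$. Then $L_{n'}\ge L/(3\cdot10^9)$. By proposition \ref{iter} and lemma \ref{eval}, the frequencies of $\Lc_n$ differ from $\partial_ah_{n-1}(\xi)$ by at most $r_n^{1.8}$. By item 1) of proposition \ref{freq}, they therefore differ from $\partial_ah_{n'}(\xi)$ by at most $e^{-1000L}$.

Fix $\kappa$ and $\ba$. Let $\tilde\kappa\ne0$ be the integer vector with $\Delta=\sum_j\tilde\kappa_j\Omega_j$, and put
$$\phi(\xi)=\sum_j\tilde\kappa_j\,\partial_jh_{n'}(\xi).$$
If \eqref{nr2} fails, then
\begin{equation}\label{bad}
\dist(\phi(\xi),\Z)\le\eta:=3\delta\prod|a_i|^{-4}.
\end{equation}
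On a given good cell of step $n'$, only $O(K)$ integers can occur in \eqref{bad}. We condition on the value of $\zeta^{(n')}$. The $\xi_j$ remain independent. Each has a density which is monotone on an interval and bounded by $\rho_j^{-2}+d_{n'}^{-1}$.

\emph{Step 3: $\kappa$ contains an active mode.} Let $X=\tilde\kappa/\omega$. Let $x$ be its restriction to the set $E$ of active modes, let $\bar x$ be the mean of $x$ over $E$, and put $\Sigma=\sum X_a$. At most $N+3$ factors are inactive, and their frequencies are larger than the active ones. So $\|X-x\|_{\ell^1}\le(N+3)\|x\|_{\ell^2}$. The test vectors $Y_1=x-\bar x1_E$ and $Y_2=1_E/|E|$ give
$$B(X,Y_1)=-|Y_1|_W^2,\qquad B(X,Y_2)=4\Sigma-\bar x,\qquad |Y_2|_W\le2 .$$
Let $\mu=\max(|Y_1|_W,|4\Sigma-\bar x|)$. Then $|\Sigma|\le\mu+|\bar x|$, whence $|E||\bar x|\le\mu+(N+4)\|x\|_{\ell^2}$, and
$$\|x\|_{\ell^2}\le\mu+|E|^{1/2}|\bar x|\le2\mu+(N+4)|E|^{-1/2}\|x\|_{\ell^2}.$$
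As $|E|\to\infty$ when $\eps\to0$, we get $|X|_W\le C\mu$. Hence there is $Y$ supported in $E$ with $|Y|_W=1$ and $|B(X,Y)|\ge c|X|_W\ge c/J$.

By \eqref{twist} and item 2) of proposition \ref{freq}, the derivative of $\phi$ in the direction $V=\omega Y$ has constant sign and modulus at least $c/J$ on the cell. So the set \eqref{bad} meets each line $\xi+\R V$ in a set of parameters of measure at most $CKJ\eta$.

Let $g$ be the joint density of the active actions. On each such line, $\sup g$ is at most half the total variation of $g$ along the line. The total variation of each one dimensional density is at most twice its supremum, which is at most $2e^{2L}$. Integrating over the lines, the conditional probability of \eqref{bad} is at most
$$CKJ\eta\,\|V\|_{\ell^1}e^{2L}\le e^{-0.02L+o(L)}\prod|a_i|^{-4}.$$

\emph{Step 4: $\kappa$ contains only inactive modes.} If $L\le L_0^2$, then $J^{-C_0}=\eps^{o(1)}$. In this case \eqref{nr2} always holds, by lemma \ref{linear} and the first bound in (H).

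Let $L>L_0^2$. Put $p_l=\sum_j\tilde\kappa_jj^{-l}$ and $|p|=\max_{l\le D\ \rm odd}|p_l|$. Let $b$ be the smallest mode in $\tilde\kappa$. Then $b\le J$, and $b\to\infty$ as $\eps\to0$. By lemma \ref{power},
$$|p|\ge cb^{-1.5(N+3)},$$
which is much larger than $b^{-D-1}$. By item 3) of proposition \ref{freq},
$$\partial_j^i\phi=\sum_l\bar e_l^{ij}p_l+O(\eps|p|)+O(b^{-D-1}).$$
By lemma \ref{sextic} there are $i\in\{1,2\}$ and $j\le j_0$ such that $|\partial_j^i\phi|\ge c|p|\ge e^{-o(L)}$ on the whole cell. With the other actions fixed, \eqref{bad} thus confines $\xi_j$ to a set of measure at most $e^{o(L)}\sqrt\eta$. The density of $\xi_j$ is at most $e^{L/5}$. So the conditional probability is at most $e^{-L/2}\prod|a_i|^{-2}$.

Summing over $\kappa$ and $\ba$ concludes the proof.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{The canonical transformations}

Each generator $\chi_i$ is a real polynomial made of finitely many terms. Its vector field is therefore analytic on $h^\mu$ for every $\mu\ge1$. Put $\Nc=\sum_j|z_j|^2/\rho_j^2$.

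\begin{lemma}\label{field2}
Let $\chi$ be one of the generators of step $n$, restricted to the modes $j\le M$ for some $M\ge J$. If $z\in\A(2)$ and $|y_j|\le t$ for $j\le J$, then, uniformly in $M$,
$$
|\{I_j,\chi\}|\le r^{3.8},\qquad |\partial_{\bar z_j}\chi|\le r^{1.8}|z_j|,\qquad |\{\Nc,\chi\}|\le r^{1.8}.
$$
\end{lemma}
\begin{proof}
The coefficients of $\chi$ are bounded by $|c|/\max(\gamma/4,|\Delta|)$, where $c$ is the corresponding coefficient of $\Rc_i$. So the sum of the moduli of the monomials at $z$ is at most $r^{3.89}$. This gives the first bound, and also controls the derivatives which fall on $y^k$.

Let $\M_j$ be the sum of the moduli of the monomials in which the mode $j$ occurs in $z^\kappa$ or among the $v$'s. The second bound follows once we show that
\begin{equation}\label{Mj}
\M_j\le r^{1.85}|z_j|^2 .
\end{equation}
For $j\le J^3$ one has $w(3Kj)-w(j)=o(L)$. If $j\le2KJ^*$, this gives $|z_j|^2\ge te^{-o(L)}$, and \eqref{Mj} follows.

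If $2KJ^*<j\le J^3$, then by (M) the largest other light factor has index $j'\ge j/3K$. So $|z_{j'}|\le e^{o(L)}|z_j|$. Each of these two factors has weight at least $\sqrt t$ in the norm. If $j'$ is far, it is determined by the other indices through the constraint. Hence $\M_j\le e^{o(L)}t^{-1}r^{3.89}|z_j|^2$.

If $j>J^3$, let $j'\ge j''$ be the moduli of the other far indices, with $j''=0$ if $q=2$. Put $b=j''+KJ$. The constraint gives $j'\ge j-b$ and $j'\ge j/3$. For $j'\le j$ it follows that
\begin{equation}\label{ratio}
w(j)-w(j')\le Cbj^{-1}\log^{s-1}j\le C\log^{s-1}b .
\end{equation}
In all cases, therefore,
$$|v_jv_{j'}|\le CL_0^2\,j^{-5/16}e^{C\log^{s-1}b}|z_j|^2 .$$
We sum over $j''$ by \eqref{tail} and obtain \eqref{Mj}.

In $\{\Nc,\chi\}$ each monomial is multiplied by $\im\sum\pm\rho_j^{-2}$, with one summand for each factor. By \eqref{Mj}, the factors with index $j\le J^3$ contribute at most $Kr^{1.85}\sum_{j\le J^3}|z_j|^2/\rho_j^2\le r^{1.84}$. It remains to treat the monomials whose far indices have moduli $j\ge j'\ge j''$ with $j>J^3$. If $j''>J^3$, the summand of the third factor is harmless, since $|v_jv_{j'}v_{j''}|\rho_{j''}^{-2}\le8L_0^2\,j\rho_j^+$ and \eqref{tail} applies.

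We take the summands of the first two factors together. If one of these factors is a $z$ and the other a $\bar z$, then by \eqref{ratio}
$$|\rho_j^{-2}-\rho_{j'}^{-2}|\rho_j\rho_{j'}\le Cbj^{-1}(\log j)^{s-1}e^{C\log^{s-1}b}.$$
If they are of the same kind, then $|\Delta|\ge j$ unless $b\ge cj$. So the coefficient gains a factor $Cb/j$. In both cases, using $|v_jv_{j'}|\le CL_0^2j^{-7/8}\rho_j\rho_{j'}$, we are left with the convergent series $\sum j^{-15/8}\log^{s-1}j$. The sum over $j''$ is again controlled by \eqref{tail}. The total is at most $e^{o(L)}r^{3.89}r^{-2}$.
\end{proof}

Consider the points of $\A(3/2)$ with $|y_j|\le t/2$ for $j\le J$. By lemma \ref{field2}, the flows of the restricted generators starting there exist up to time one, and can be composed, without leaving the region where the lemma applies. They preserve the Lebesgue measure on finitely many modes and hardly change $\Nc$. As $M\to\infty$ they converge uniformly, in $h^2$, to the flows of the $\chi_i$.

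Let $\Phi_n$ be the composition of the time one flows of $\chi_0,\dots,\chi_{i_*-1}$, written from left to right. We obtain
\begin{equation}\label{Phi}
|\Phi_n(z)_j-z_j|\le r_n^{1.7}|z_j|,\qquad |I_j(\Phi_n(z))-I_j(z)|\le r_n^{3.7},
\end{equation}
and, for every compact set $E$ of such points,
\begin{equation}\label{transport}
\Pb(\Phi_n(E))\ge e^{-r_n^{1.7}}\,\Pb(E).
\end{equation}
Indeed, \eqref{transport} holds for the restricted flows by the change of variables formula. For large $M$ their images of $E$ lie in any given neighbourhood of the compact set $\Phi_n(E)$, so the inequality passes to the limit.

By Taylor's formula and lemma \ref{loop}, the Lie series represent the compositions with these flows on an $h^2$ neighbourhood of the points considered. In particular $(\Lc_n+P_n)\circ\Phi_n=H_n^+$.

\subsection{Conclusion of the proof}

Let $\G$ be the set of the $z\in\A(1)$ whose actions $\xi$ lie in a good cell at every step and fulfill
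$$\dist\big(\xi_j,\{d_n,2d_n,\dots\}\big)\ge r_n^3\qquad\text{for all } n\ge1,\ j\le J_n .$$
For an exponential variable of any mean, one such condition fails with probability at most $4r_n^3/d_n$. With proposition \ref{measure} we get $\Pb(\G)\ge1-CL_0^{-2}$. The cells are locally constant on the closed set defined by these conditions. So $\G$ is compact, and it is invariant under rotations of the angles.

For $z\in\G$ put $\Psi_n(z)=\Phi_0\circ\dots\circ\Phi_n(z)$, where each $\Phi_k$ is the map attached to the cell of $z$. By \eqref{Phi} this is well defined, and
\begin{equation}\label{close}
|\Psi_n(z)_j-z_j|\le\eps^{1/300}|z_j| .
\end{equation}

The map $\Psi_n$ is injective on $\G$. Suppose that $\Psi_n(z)=\Psi_n(z')$, and that $z,z'$ have the same cells up to step $k-1<n$. We can cancel $\Phi_0,\dots,\Phi_{k-1}$. By \eqref{Phi} the actions of $z$ and $z'$ then differ by less than $r_k^3$, so they have the same cell at step $k$. By induction all their cells up to step $n$ agree, and $z=z'$. Applying \eqref{transport} on each of the finitely many cells, we get
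\begin{equation}\label{mass}
\Pb(\Psi_n(\G))\ge(1-\eps^{1/300})\,\Pb(\G).
\end{equation}

The coordinate $z_j$ is a term of step $0$ with finite norm; if $j>J_0$ we take $q=1$ and $\nu=\Lambda=j$. Re-expansion does not increase norms. So, by lemma \ref{loop}, $U_j^n=z_j\circ\Psi_n$ is a Hamiltonian of step $n$ with norm at most some $C_j$, and $|U_j^n-U_j^{n-1}|\le C_jr_n$ on $\G$. In view of \eqref{close}, $\Psi_n$ converges uniformly on $\G$, in every $h^\mu$, to a continuous map $\Psi$. The set $\mathcal T=\Psi(\G)$ is compact. The bound \eqref{mass} passes to the limit as before, and gives the estimate of $\Pb(\mathcal T)$.

Fix the actions $\xi$ of a point of $\G$, and put $U(\theta)=\Psi\big((\sqrt{\xi_j}e^{\im\theta_j})_j\big)$. Item (ii) follows from \eqref{close}. By proposition \ref{iter}, the frequencies of $\Lc_n$ converge to a limit $\Omega$, with error at most $2r_n^{1.7}$. Any fixed integer vector $\kappa\ne0$ is relevant for large $n$. Then (NR) gives $|\kappa\cdot\Omega|\ge\delta_n-2|\kappa|r_n^{1.7}>0$. So the $\Omega_j$ are rationally independent.

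Since $\Psi_n$ is canonical,
$$
\{U_j^n,\Lc_n\}=\{z_j,H\}\circ\Psi_n-\{U^n_j,Z_{i_*}+\Rc_{i_*}\}.
$$
By lemma \ref{bracket}, the last bracket is $O(C_jr_n)$ on $\G$. The left side is the derivative of $U_j^n$ along the flow of $\Lc_n$. Integrating in time and letting $n\to\infty$, we see that $t\mapsto U(\theta-\Omega t)$ solves \eqref{kg}. This proves (i).

Finally, suppose that $U(\theta)=U(\theta')$. By uniqueness of solutions and density of the orbits, $U$ is invariant under translation by $\theta'-\theta$. By (ii), the Fourier coefficient of $U_j$ on $e^{\im\theta_j}$ is not zero. Hence $\theta_j'=\theta_j$ for all $j$. \qed

\appendix
\section{Technical Lemmas}

\subsection{Proof of lemma \ref{mult}}

If $\kappa\ne0$, then $|\Delta|\ge\gamma$ by (NR). If $\kappa=0$, then $q$ is $0$ or $2$. In the latter case either $a_1=-a_2$ and $\Delta=0$, or $|\Delta|\ge1/2$. This proves the last statement. It remains to check (a) and (b), with $B=\gamma^{-9}$, for $\psi(\Delta)$ and $\psi(\Delta)/\Delta$.

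(a) Write $\Delta=x+y$, where $x$ is an integer affine form in $\ba$, and $y$ is a constant in $[0,1]$ plus $\sum\lambda(a_i)1_{|a_i|>J}$. After any affine substitution, $y$ has norm at most $X/2$ in $\K$, where $X=CJ$. On $|x|>X$ one has $\psi(\Delta)=1$ and
$$\Delta^{-1}1_{|x|>X}=\sum_{l\ge0}(-y)^l\big(1_{|x|>X}/x\big)^{l+1}.$$
This series has norm at most $C$, since for $l\ge1$ the sequence $(1_{|x|>X}/x)^{l+1}$ has $\ell^1$ norm at most $CX^{-l}$.

The rest is a sum of $O(X)$ functions $1_{x=k}\,\Gamma(k+y)$. Here $\Gamma$ is $\psi$ or $\psi(\cdot)/\cdot$, smoothly cut off to $[-4X,4X]$. For $\tilde\lambda=\lambda1_{|a|>J}$ one has $e^{\im\tau\tilde\lambda}=1+\im\tau\tilde\lambda+O(\tau^2\tilde\lambda^2)$, with $\tilde\lambda^2\in\ell^1$. Hence $\|e^{\im\tau y}\|_\K\le C(1+J|\tau|)^6$. By Fourier inversion, $\|\Gamma(k+y)\|_\K\le CJ^7\gamma^{-8}$. The total is at most $CJ^8\gamma^{-8}\le\gamma^{-9}$.

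(b) Take a line, and let $|x|>AS^3$ be complex. If the two nonzero entries of $\bu$ are equal, then $\Delta=\pm2x+O(S)$, so $|\Delta|\ge1$. If they are opposite, then, since $\lambda$ is odd,
$$\Delta=\Delta_\infty+\lambda(x+b)-\lambda(x+b'),\qquad |b|+|b'|\le S .$$
Modulo an integer, $\Delta_\infty$ is the divisor of $\kappa$ with at most one far index, and that index has modulus at most $S$. By (H) and the Cauchy estimates,
$$|\Delta-\Delta_\infty|\le CS|x|^{-2}\le CA^{-2}S^{-5}\le\tfrac12\delta S^{-4}.$$
If $\kappa\ne0$, (NR) gives $|\Delta|\ge\gamma/2$. If $\kappa=0$, then $q=2$ and $\Delta_\infty=\pm(b-b')$, so either $\Delta\equiv0$ or $|\Delta|\ge1/2$. In all cases the two multipliers are either $0$, or $1$ and $1/\Delta$. They are holomorphic and bounded by $2/\gamma$. \qed

\subsection{Odd power sums}

\begin{lemma}\label{power}
Let $a_1,\dots,a_q$ be nonzero integers, no two of which are opposite. Let $b=\min|a_i|$ and $p_l=\sum a_i^{-l}$. Then $\max_{l\le q\ \rm odd}|p_l|\ge c_qb^{-3q/2}$.
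\end{lemma}
\begin{proof}
Put $F(x)=\prod(1+bx/a_i)$ and $\mu=\max_{l\le q\ \rm odd}b^l|p_l|$. As power series,
$$F(x)=F(-x)\exp\Big(2\sum_{l\ \rm odd}b^lp_lx^l/l\Big).$$
The polynomial $F(x)-F(-x)$ has degree at most $q$, so it is bounded by $C_q\mu$ on $|x|\le2$. It suffices to show that $\mu\ge c_qb^{-q/2}$. We may change all the signs at once.

Suppose that all the $a_i$ with $|a_i|\le2b$ are positive. Then $F(-1)=0$ and $F(1)\ge2^{-q}$. Otherwise both signs occur among these $a_i$, and we may assume that at most $q/2$ of all the $a_i$ are negative. Let $a\le2b$ be a positive one, and take $x=a/b$. Then $F(-x)=0$. In $F(x)=\prod(1+a/a_i)$ the factors with $a_i>0$ are at least $1$. The others have modulus at least $1/(a+1)$, since $a_i\ne-a$. So $|F(x)|\ge(3b)^{-q/2}$.
\end{proof}

\subsection{The sextic normal form}

\begin{lemma}\label{sextic}
There are $j_0$ and $c>0$ such that, for every real vector $(p_l)_{l\le D\ \rm odd}$,
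$$\max_{i=1,2}\ \max_{j\le j_0}\Big|\sum_l\bar e_l^{ij}p_l\Big|\ge c\max_l|p_l| .$$
\end{lemma}
\begin{proof}
We first compute $F_j(a)=\partial_j^2\partial_ah^{(6)}$ for fixed $j$ and $a>3j$. Write the part of $H$ of degree four as $\sum c_MM$. Let $k_M$ be the Fourier mode of the monomial $M$ in the angles, and $\Delta_M$ its divisor. The quartic monomials which are not relevant have four far factors, so they do not contribute to the coefficient of $I_j^2I_a$. This coefficient is therefore the same as in
\begin{equation}\label{z6}
\langle H_6\rangle-\frac12\sum_{k_M\ne0}\frac{|c_M|^2}{\Delta_M}\,(k_M\cdot\partial_I)|M|^2,
\end{equation}
where $H_6$ is the part of $H$ of degree six.

The first summand contributes a constant times $\omega_j^{-2}\omega_a^{-1}$. In the second, the modes of $M$ must be $j,j,a,b$ with $b\in\{a,a\pm2j\}$. Then $|c_M|^2$ is a constant times $(\omega_j^2\omega_a\omega_b)^{-1}$. Thus $F_j$ is an explicit odd function, holomorphic at infinity.

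Put $a=j\alpha$ with $\alpha\in\C$, $|\alpha|\ge4$, and let $j\to\infty$. All the divisors have modulus at least $j$, and contribute $O(j^{-5})$, with two exceptions up to conjugation. These are $z_j^2z_a\bar z_{a+2j}$ and $\bar z_j^2z_a\bar z_{a-2j}$. Their divisors $\Delta_\pm=\omega_a\pm2\omega_j-\omega_{a\pm2j}$ fulfill
$$j\Delta_\pm\longrightarrow\pm m\,\frac{(\alpha\pm1)^2}{\alpha(\alpha\pm2)} .$$
The two constants in $|c_M|^2$ are equal and not zero, since $f'''(0)\neq0$. Their contribution to $j^3F_j(j\alpha)$ therefore tends to a nonzero multiple of $(\alpha+1)^{-2}-(\alpha-1)^{-2}$. So, uniformly on $|\alpha|\ge4$,
$$j^3F_j(j\alpha)\longrightarrow\frac{C_1}\alpha+C_2\frac{\alpha}{(\alpha^2-1)^2},\qquad C_2\ne0 .$$
Comparing coefficients, we get $\bar e_1^{2j}=O(j^{-2})$ and $\bar e^{2j}_l\sim\frac{l-1}2C_2\,j^{l-3}$ for odd $l\ge3$.

Let $p\ne0$, and let $l$ be the largest index with $p_l\ne0$. If $l\ge3$, the term of index $l$ dominates for large $j$, so the sum with $i=2$ is not zero. If $l=1$, the sum with $i=j=1$ is not zero, by \eqref{twist}. The conclusion follows by compactness of the unit sphere.
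\end{proof}

\end{document}
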